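# Cohen–Lenstra moments and moments of quadratic L-functions in characteristic two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Cohen–Lenstra moment predictions, abelian and non-abelian, for quadratic extensions of $\mathbb F_q(x)$ when $q$ is a fixed, sufficiently large power of 2. In the same sense we prove the conjectured asymptotics for every moment of their L-functions. Both results follow from a comparison theorem: in degrees below the genus, the twisted cohomology of the space of hyperelliptic equations is the same in characteristics 2 and 0.

## 1. Introduction

### 1.1. Previous results

For odd $q$, Ellenberg, Venkatesh and Westerland [EVW] proved the Cohen–Lenstra heuristics over $\mathbb F_q(x)$ in the limit where first the genus and then $q$ tends to infinity. Landesman and Levy [LL] computed each moment for every fixed large odd $q$, and Ma [Ma] sharpened the error terms. Also for large odd $q$, all moments of quadratic L-functions were determined by Bergström–Diaconu–Petersen–Westerland [BDPW] together with Miller–Patzt–Petersen–Randal-Williams [MPPR].

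These works pass from $\mathbb C$ to $\mathbb F_q$ through a good compactification of a space of tame covers. In characteristic 2 every branch point of a double cover is wild, and that method is unavailable. The stable compactification of the hyperelliptic locus is singular [Be], and point counts of pointed hyperelliptic curves differ from those in odd characteristic from genus 3 on [Bg, §10].

For even $q$, Bae and Jung [BJ] computed the first moment of the L-functions, and MacMillan [Mac, Conjecture 3.1] conjectured all moments. I know of no earlier computation of a Cohen–Lenstra moment for fixed even $q$, leaving aside the group $\mathbb Z/3$, which is accessible through cubic extensions.

### 1.2. New results

Let $g\ge1$ and $n\in\{2g+1,2g+2\}$. For $q$ a power of 2, let $\mathcal F_n(q)$ be the set of separable quadratic extensions $K/\mathbb F_q(x)$ of genus $g$ in which $\infty$ is ramified ($n$ odd) or split ($n$ even). Put $u=0$ for $n$ odd and $u=1$ for $n$ even.

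Let $\mathcal O_K$ be the integral closure of $\mathbb F_q[x]$ in $K$. Let $\Pi_K$ be the Galois group of the maximal unramified pro-odd extension of $K$ that is split completely above $\infty$. It carries an involution, well defined up to conjugacy.

**Theorem 1.** Let $H$ be a finite group of odd order with an action of $\mathbb Z/2=\langle\sigma\rangle$, such that the elements $a^{-1}\sigma(a)$ generate $H$. Put $M=H_2(H\rtimes\mathbb Z/2,\mathbb Z)$. There are $C,\gamma,g_0>0$ such that, for every power $q$ of 2 and every $g\ge g_0$,
$$\left|\frac1{\#\mathcal F_n(q)}\sum_{K\in\mathcal F_n(q)}\#\mathrm{Sur}_{\mathbb Z/2}(\Pi_K,H)-\frac{\#M[q-1]}{[H:H^\sigma]^{u}}\right|\le C^gq^{-\gamma g}.$$
In particular, let $H$ be abelian of odd order and let $q$ be a fixed power of 2, large in terms of $H$. Then the average of $\#\mathrm{Sur}(\mathrm{Cl}(\mathcal O_K),H)$ tends to $\#(\wedge^2H)[q-1]/|H|^u$ as $g\to\infty$.

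The last assertion is the case $\sigma=-1$. The method of moments [EVW, Proposition 8.3] gives the following.

**Corollary.** Let $p$ be an odd prime and $H$ a finite abelian $p$-group. Consider the upper and lower limits, as $g\to\infty$, of the proportion of $K\in\mathcal F_{2g+1}(q)$ with $\mathrm{Cl}(\mathcal O_K)[p^\infty]\cong H$. Both tend to $\prod_{i\ge1}(1-p^{-i})/\#\mathrm{Aut}\,H$ as $q\to\infty$ through powers of 2 with $q\not\equiv1\pmod p$.

Next let $Q_r(q;g)$ be the moment polynomial predicted by the recipe of Conrey, Farmer, Keating, Rubinstein and Snaith. It is written out in §8.

**Theorem 2.** For each $r\ge1$ there is $C_r$ such that, for every power $q\ge C_r$ of 2 and every $g\ge17$,
$$\left|\frac1{\#\mathcal F_{2g+1}(q)}\sum_{K\in\mathcal F_{2g+1}(q)}L(\tfrac12,\chi_K)^r-Q_r(q;g)\right|\le C_r^{\,g}\,q^{-(g-17)/34}.$$
So MacMillan's conjecture holds for the $r$-th moment for all sufficiently large even $q$.

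As in odd characteristic, the lower bound on $q$ depends on $H$ or $r$.

### 1.3. The comparison theorem

We start from Bertin's idea [Be]. Hyperelliptic curves in characteristic 2 form the complement of a discriminant in an affine space of equations $y^2+hy=f$, modulo a non-reductive group. The unipotent part of that group puts singular equations in normal form.

Let $Y$ be the affine space over $\mathbb Z$ of pairs $h=\sum h_ix^i$, $f=\sum f_ix^i$ with $\deg h\le\lfloor n/2\rfloor$ and $\deg f\le2g+1$. Regard $h$ and $f$ as binary forms of degrees $m=g+1$ and $2m$. Then $y^2+hy=f$ defines a double cover of $\mathbb P^1$.

This cover is smooth exactly where a polynomial $\Delta\in\mathbb Z[Y]$ is nonzero ([Be, §3], [Liu, §2]). The smooth examples $(1,x^{2g+1})$ and $(x^{g+1},x)$ show that $\Delta\not\equiv0\pmod 2$.

Put $c=f_{2g+1}$ for $n$ odd and $c=h_{g+1}$ for $n$ even. Define
$$D=\{c\Delta=0\},\qquad U=Y\setminus D,\qquad U_n=U\cap\{c=1\}.$$
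Then $U_n$ has relative dimension $d_n=n+g+1$, and $Y$ has relative dimension $d=d_n+1$. Over $\mathbb Z[1/2]$, completing the square gives $U_n\cong\mathbb A^{g+1}\times\mathrm{Conf}_n$, where $\mathrm{Conf}_n$ is the space of monic squarefree polynomials of degree $n$.

The smooth group $\mathcal G$ of substitutions
$$x\mapsto ax+b,\qquad y\mapsto ey+\alpha(x),\qquad \deg\alpha\le g,$$
acts on $Y$ and preserves $U$. We call a sheaf or complex *equivariant* if its pullbacks by the action and by the projection are isomorphic.

Let $k=\overline{\mathbb F}_2$ and $W=W(k)$. Let $s$ and $\bar\eta$ be the special and geometric generic points of $\operatorname{Spec}W$. Let $\ell$ be an odd prime.

**Theorem 3.**

(a) Let $\mathcal L$ be any $\mathcal G$-equivariant lisse sheaf of $\mathbb F_\ell$-vector spaces or free $\mathbb Z_\ell$-modules on $U_W$. The specialization map
$$H_c^{2d_n-i}(U_{n,s},\mathcal L)\to H_c^{2d_n-i}(U_{n,\bar\eta},\mathcal L)$$
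is bijective for $i<g$ and surjective for $i=g$.

(b) For any lisse $\mathbb F_\ell$- or $\mathbb Q_\ell$-sheaf $\mathcal L$ on $U_{n,W}$, every cohomology group of either geometric fibre has dimension at most $3^{11n}\operatorname{rk}\mathcal L$.

The proof of (a) uses no compactification. We study nearby cycles along $D$ through the grading on the versal deformation of each singularity, a device going back to Pinkham. In characteristic 2 the cusp $y^2=x^{2\delta+1}$ has $\delta-1$ extra deformation parameters whose weights have the opposite sign to the others. We show that the nearby cycles cancel along these directions wherever $h\ne0$. The remaining locus $h=0$ has codimension at least $g+1$.

Theorems 1 and 2 combine Theorem 3 with the homological results of [LL], [BDPW] and [MPPR].

## 2. Tools

In §§2–5 the coefficients are $\mathbb F_\ell$ and all functors are derived. For a $W$-scheme $X$, with $\bar\jmath:X_{\bar\eta}\to X$, the nearby cycles are $\Psi\mathcal M=(\bar\jmath_*\bar\jmath^{\,*}\mathcal M)|_{X_s}$.

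The functor $\Psi$ commutes with regular base change, and so does $\iota^!$ for a closed immersion $\iota$. This follows from smooth base change and Popescu's theorem. In particular both preserve equivariance and commute with passage to completions of excellent local rings.

On a variety, write $\mathcal M\in P^{\le a}$ if $\mathcal M$ is constructible and $\dim\operatorname{supp}\mathcal H^j\mathcal M\le a-j$ for all $j$. We use three standard facts [BBD, §4].

* **(P1)** $P^{\le a}$ is preserved by nearby cycles, by quasi-finite pullback, and by tensoring with a constructible sheaf.
* **(P2)** If a closed immersion $\iota$ is cut out by $e$ equations, then $\iota^!P^{\le a}\subset P^{\le a+e}$.
* **(P3)** If $\mathcal M\in P^{\le a}$ has support of dimension at most $b$, then $H^j_c(\mathcal M)=0$ for $j>a+b$.

We also use Braden's hyperbolic localization theorem over a general base, due to Richarz [Ri, Theorem B and its Corollary]. Let $X$ be affine of finite type over a noetherian $W$-scheme, with a $\mathbb G_m$-action over that base. Let $X^0$ be the fixed locus and $X^+$ the attractor, with inclusion $\iota:X^0\to X^+$ and limit map $p:X^+\to X^0$. For equivariant bounded below complexes:

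* **(H1)** On $X^+$ one has $\iota^!\cong p_!$.
* **(H2)** The functor $\mathcal M\mapsto p_!(\mathcal M|_{X^+})$ commutes with $\Psi$.

Here is a special case. Let $X$ be an affine space over $W$ with positive weights, $j:V\to X$ an invariant open subset, and $\mathcal L$ an equivariant lisse sheaf on $V$. By (H2), $R\Gamma_c(X_s,\Psi j_!\mathcal L)=R\Gamma_c(V_{\bar\eta},\mathcal L)$. Since $\Psi j_!\mathcal L$ restricts to $\mathcal L$ on $V_s$, there is an exact triangle
$$R\Gamma_c(V_s,\mathcal L)\to R\Gamma_c(V_{\bar\eta},\mathcal L)\to R\Gamma_c\big((X\setminus V)_s,\Psi j_!\mathcal L\big).\tag{2.1}$$

## 3. A local vanishing theorem

Let $R=W[[u_1,\dots,u_d]]$, with maximal ideal $\mathfrak m$, and let $Z=\operatorname{Spec}R$. Fix weights $w_i\in\mathbb Z$ and put
$$\theta=\sum w_iu_i\,\partial/\partial u_i,\qquad Z^+=V(u_i:w_i<0),\qquad Z^0=V(u_i:w_i\ne0).$$
Let $\iota:Z^0_s\to Z^+_s$ be the inclusion and $p:Z^+_s\to Z^0_s$ the coordinate projection.

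**Proposition 3.1.** Let $D\subset Z$ be a reduced divisor that contains $Z^+$ and does not contain $Z_s$. Suppose that $\theta$ preserves the prime ideal of each component of $D$. Let $\mathcal L$ be any lisse sheaf on $Z\setminus D$, with extension by zero $j_!\mathcal L$. Then, for every constructible sheaf $\mathcal E$ on $Z^0_s$,
$$\iota^!\big((\Psi j_!\mathcal L)|_{Z^+_s}\otimes p^*\mathcal E\big)=0.$$

No equivariance of $\mathcal L$ is assumed. The proof shows that it is automatic.

*Proof.* **Step 1: eigenvectors.** Let $N$ be a finite $R$-module without 2-torsion. Suppose it has an operator $\theta$ satisfying the Leibniz rule, and that all the operators $\binom\theta j$ preserve $N$. We claim that $N$ is generated by eigenvectors of $\theta$ with eigenvalues in $\mathbb Z_2$. We call these eigenvalues weights.

The identity $\binom\theta j(ab)=\sum_i\binom\theta i a\cdot\binom\theta{j-i}b$ shows that $\mathfrak m^rN$ is stable. So the ring of integer-valued polynomials, modulo $2^r$, acts on the finite length $W$-module $N/\mathfrak m^rN$. By Mahler's theorem this is the ring of locally constant functions $\mathbb Z_2\to\mathbb Z/2^r$.

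Its idempotents split $N/\mathfrak m^rN$ into finitely many summands, on each of which it acts by evaluation at some $w\in\mathbb Z_2$. The transition maps in $r$ are surjective on each weight summand. Hence weight vectors of $N/\mathfrak mN$ lift to $N$, and Nakayama's lemma proves the claim.

The ideal of $D$ is stable under the $\binom\theta j$, because it is $\theta$-stable and $\mathcal O_D$ is torsion-free. It is principal, so it has a generator $\varphi$ that is an eigenvector.

**Step 2: lifting $\theta$.** Choose a connected Galois cover of $Z\setminus D$, with group $\Gamma$, that trivializes $\mathcal L$. Let $S$ be the normalization of $R$ in it. The derivation $\theta$ extends uniquely to $\operatorname{Frac}S$ and commutes with $\Gamma$. We show that all $\binom\theta j$ preserve $S$.

The map $a\mapsto\sum_j\binom\theta j(a)T^j$ is a ring homomorphism $R[1/\varphi]\to R[1/\varphi][[T]]$ that is the identity modulo $T$. By étaleness it extends uniquely to such a homomorphism for $S[1/\varphi]$. Uniqueness after inverting 2 shows that the extension is given by the same formula. So the $\binom\theta j$ preserve $S[1/\varphi]$.

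Now let $\mathfrak q$ be a height one prime of $S$ above a component $(\pi)$ of $D$. Its residue characteristic is 0. After strict henselization, $S_{\mathfrak q}$ is therefore obtained by adjoining a root $\pi^{1/e}$, and
$$\theta(\pi^{1/e})=\pi^{1/e}\,\theta(\pi)/(e\pi)$$
is integral. Thus $\theta$ preserves the $\mathbb Q$-algebra $S_{\mathfrak q}$, and so do the $\binom\theta j$. Since $S$ is the intersection of its localizations at height one primes, they preserve $S$.

By Step 1, $S$ is generated over $R$ by nonzero eigenvectors $b_1,\dots,b_t$. The norm of $b_i$ is an eigenvector in $R$, so it has integral weight. Hence the weights of the $b_i$ lie in $|\Gamma|^{-1}\mathbb Z$.

**Step 3: algebraization.** Let $R^\natural=\bigoplus R_w$ and $S^\natural=\bigoplus S_w$ be the sums of the eigenspaces. The ring $R_0$ is the completion of the weight zero subring of $W[u_1,\dots,u_d]$, and $R^\natural=R_0[u_1,\dots,u_d]$. So $R^\natural$ is excellent. Its completion at its unique maximal homogeneous ideal $(2,u_1,\dots,u_d)$ is $R$. By graded Nakayama, a finite graded $R^\natural$-module with zero completion is zero.

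In an equation $b=\sum a_ib_i$ with $b$ of weight $w$, we may replace each $a_i$ by its homogeneous component of weight $w-\mathrm{wt}(b_i)$. This is checked modulo each $\mathfrak m^r$. It follows that the $b_i$ generate $S^\natural$ over $R^\natural$.

Taking $b=0$ shows that every $R$-linear relation among the $b_i$ is a limit of sums of homogeneous relations. Submodules of $R^t$ are closed, so the homogeneous relations generate all relations. Therefore $S^\natural\otimes_{R^\natural}R=S$.

We have $(S^\natural)^\Gamma=R^\natural$. The kernel and cokernel of $S^\natural\otimes_{R^\natural} S^\natural\to\prod_\Gamma S^\natural$ are finite graded modules. They are killed by a power of $\varphi$ after completion, hence also before. So $S^\natural[1/\varphi]$ is a $\Gamma$-torsor over $R^\natural[1/\varphi]$.

Multiply all weights by $|\Gamma|$. We obtain a $\mathbb G_m$-action on $X=\operatorname{Spec}R^\natural$ over $\operatorname{Spec}R_0$, and an equivariant lisse sheaf $\mathcal L^\natural$ on $\{\varphi\neq0\}$ that pulls back to $\mathcal L$.

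**Step 4: conclusion.** We have $X^0=Z^0$, and $X^+$ is the affine space over $Z^0$ on the variables of positive weight. It pulls back to $Z^+$, and $\varphi$ vanishes on it. So $j_!\mathcal L^\natural$ is zero on $X^+$, and (H2) gives
$$p_!\big((\Psi j_!\mathcal L^\natural)|_{X^+_s}\big)=0.$$
By the projection formula this remains true after tensoring with $p^*\mathcal E$. Apply (H1), and then pull back along the regular morphism $Z\to X$. ∎

## 4. Nearby cycles along the discriminant

We return to $Y$ and its divisor $D$. Fix an equivariant lisse $\mathbb F_\ell$-sheaf $\mathcal L$ on $U_W$, and write $\Psi=\Psi j_!\mathcal L$. This is a $\mathcal G$-equivariant complex on $Y_s$, and $\Psi\in P^{\le d}$. In §§4.1–4.2 we work in characteristic 2.

### 4.1. A stratification

If $c\ne0$, the curve is smooth above $\infty$ and hence reduced. For a reduced curve and $\xi\in\mathbb A^1$, let $\delta_\xi$ be the largest $e$ such that
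$$(x-\xi)^e\mid h\quad\text{and}\quad(x-\xi)^{2e}\mid f+h\alpha+\alpha^2\ \text{ for some }\alpha.$$
This is the usual $\delta$-invariant. It is positive exactly when the curve is singular above $\xi$.

Suppose $\xi=0$ and $\delta=\delta_0\ge1$. After a shift of $y$ we have $x^\delta\mid h$ and $x^{2\delta}\mid f$. There are two cases.

* **Split:** $\operatorname{ord}_0h=\delta$. By Hensel's lemma, a linear change of $y$ over $k[[x]]$ gives $y^2+x^\delta y=0$.
* **Cuspidal:** $\operatorname{ord}_0h>\delta$. A further shift by a multiple of $x^\delta$ gives $\operatorname{ord}_0f=2\delta+1$, by maximality of $\delta$. Here $\delta\le g$: use the degree of $h$ if $h\ne0$, and the odd part of $f$ if $h=0$.

For a tuple $\boldsymbol\delta=(\delta_1,\dots,\delta_r)$ of positive integers, let $T_{\boldsymbol\delta}$ be the set of $(h,f,\xi_1,\dots,\xi_r)$ such that $c\ne0$ and the curve is singular exactly above the distinct points $\xi_i$, with invariants $\delta_i$.

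**Lemma 4.1.** The set $T_{\boldsymbol\delta}$ is locally closed. Its quotient by the free action of the permutations preserving $\boldsymbol\delta$ maps finitely and bijectively onto a locally closed subset of $Y_s$. Finitely many such subsets partition $D_s\cap\{c\ne0\}$.

*Proof.* Consider the scheme of $(h,f,P,\alpha)$ with $c\ne0$, $P$ monic of degree $e$, $\deg\alpha<e$, $P\mid h$ and $P^2\mid f+h\alpha+\alpha^2$. It is affine over $\{c\neq0\}$. We check the valuative criterion of properness.

Suppose $h,f,c^{-1}$ are integral. The roots of $P$ lie under singular points, which cannot specialize to $\infty$. So $P$ is integral. Next, $\alpha^2$ is the remainder of $f+h\alpha$ modulo $P^2$. For the Gauss norm this gives $|\alpha|^2\le\max(1,|\alpha|)$, so $\alpha$ is integral.

Thus the scheme is finite over $\{c\ne0\}$. Forgetting $\alpha$, the set of $(h,f,P)$ with $P\mid\prod_\xi(x-\xi)^{\delta_\xi}$ is closed, and finite over $\{c\ne0\}$. It follows that $\sum\delta_\xi$ is upper semicontinuous, hence bounded. Over the locus $\sum\delta_\xi=e$ this finite map is bijective. Now stratify by the root multiplicities of $P$. ∎

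### 4.2. A slice

Fix $\boldsymbol\delta$ with $\delta:=\delta_1\le g$, and put $\nu=2\delta+1$. Define affine subspaces of $Y_s$ by
$$A=\{x^{\delta+1}\mid h,\ \ f\equiv x^\nu\bmod x^{\nu+1}\},\qquad A_0=A\cap\{x^{2\delta}\mid h\}.$$
We do not require $c\ne0$ here. The inclusion $\iota:A_0\to A$ is cut out by at most $\delta-1$ equations.

Let $B\subset T_{\boldsymbol\delta}$ be the locus where $\xi_1=0$ and $(h,f)\in A$. The projection $\beta:B\to A$ is quasi-finite. Put
$$\mathcal E=\beta_!\mathbb F_\ell,\qquad\mathcal M=\Psi|_A\otimes\mathcal E.$$

### 4.3. Vanishing away from $h=0$

**Proposition 4.2.** Let $o=(\bar h,\bar f)\in Y(k)$ with $\bar h\ne0$.

(a) If the curve has a split singular point above $\mathbb A^1$, then $\Psi_o=0$.

(b) If $o\in A_0$, then $(\iota^!\mathcal M)_o=0$.

*Proof.* In (a), translate the split point to $x=0$. Let $(R,\mathfrak m)$ be the completed local ring of $Y_W$ at $o$. We construct coordinates on $R$ to which Proposition 3.1 applies.

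Let $\Sigma\subset\mathbb P^1(k)$ be the zero set of the binary form $\bar h$, with multiplicities $a_\xi$, so that $\sum a_\xi=m$. All singular points lie above $\Sigma$. If $c(o)=0$, then $\infty\in\Sigma$.

**Step 1: normal forms for the double cover.** At $\xi\in\Sigma$ use the parameter $v=x-\xi$. At $\infty$ use $v=1/x$ and the pair $(v^mh,v^{2m}f)$. We allow changes $y\mapsto ey+\alpha$ over $R[[v]]$, with $\alpha(0)=0$ if $\xi=\infty$. They act by
$$(h,f)\mapsto\big((h+2\alpha)/e,\ (f-h\alpha-\alpha^2)/e^2\big).$$
At $\infty$ they multiply $c$ by a unit.

If $e-1$ and $\alpha$ have coefficients in $\mathfrak m^r$ with $r\geq1$, the pair changes by $-((e-1)\bar h,\alpha\bar h)$ modulo $\mathfrak m^{r+1}$, because $2\in\mathfrak m$. The space of first order deformations modulo these changes is therefore
$$N_\xi=(k[[v]]/v^{a_\xi})^2\quad(\xi\ne\infty),\qquad N_\infty=v^\varepsilon k[[v]]/(v^{a_\infty})\ \oplus\ vk[[v]]/(v^{a_\infty+1}).$$
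Here $\varepsilon=1$ for $n$ odd and $\varepsilon=0$ for $n$ even.

By successive approximation, the universal pair is equivalent at $\xi$ to
$$(\text{a fixed lift of }(\bar h,\bar f)\text{ to }W[[v]])+\sum_\mu t_\mu\mu,\qquad t_\mu\in\mathfrak m,$$
where $\mu$ runs over the monomial basis of $N_\xi$. At $\infty$ we take the lift from $Y(W)$. The differentials $dt_\mu$ are the components of the reduction map $T_oY_s\to N_\xi$. Write $t'$ for the collection of all parameters belonging to points $\xi\ne0$.

A binary form of degree $e$ can be prescribed arbitrarily along a divisor of degree at most $e+1$. This has two consequences.

1. The map $T_oY_s\to\bigoplus_{\xi\in\Sigma}N_\xi$ is surjective. Indeed, we prescribe $\dot h$ along a divisor of degree $m$, and $\dot f$ along one of degree $m+1$.
2. The tangent vectors with $x^{a_0}\mid\dot h$ and $x^{2a_0}\mid\dot f$ surject onto $\bigoplus_{\xi\ne0}N_\xi$. The divisor for $\dot f$ now has degree $m+1+a_0\le2m+1$.

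**Step 2: coordinates in case (a).** First apply a lift of the change of $y$ from §4.1. Step 1 then gives the local equation
$$F=y^2+x^\delta y+\sum t_\mu\mu,\qquad\mu\in\{x^i,\ x^iy:0\le i<\delta\}.$$
Give $x,y$ the weights $1,\delta$. Give $t_\mu$ the weight $\mathrm{wt}(\mu)-2\delta$, which is negative. By (1), the $t_\mu$ and $t'$ extend to a coordinate system of $R$ over $W$. Give $t'$ and the added coordinates weight 0. Then $Z^+=Z^0$.

**Step 3: coordinates in case (b).** Give $x,y$ the weights $2,\nu$. Let $I\subset R$ be the ideal of $A$; it contains 2. At the point $x=y=0$ we now allow all continuous $R$-automorphisms of $R[[x,y]]$, and multiplication of the equation by a unit.

First work over $R/I$. Since $\nu$ is odd, a change of $x$ tangent to the identity makes $f=x^\nu$. Write $h=\sum_{i>\delta}h_i^*x^i$ in the new coordinate. The elements $h^*_{\delta+1},\dots,h^*_{2\delta-1}$ are obtained from $h_{\delta+1},\dots,h_{2\delta-1}$ by a unitriangular matrix. So they generate the ideal of $A_0$.

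Every monomial of weight at least $\mathrm{wt}(x^{2\delta}y)=3\nu-2$ is divisible by $y^2$ or by $x^{\nu-1}$. Multiplying the equation by $1-\lambda$ turns a term $y^2\lambda$ into $x^\nu\lambda$. The substitution $x\mapsto x+\lambda/\nu$ removes a term $x^{\nu-1}\lambda$. Since $3\nu-2>2\nu$, all other changes have strictly greater weight. So this process converges to
$$y^2-x^\nu+\sum_{\delta<i<2\delta}h_i^*x^iy.$$

Lift these transformations to $R$. Modulo $\mathfrak m$ the equation is now $y^2-x^\nu$, whose Tjurina algebra is $k[[x,y]]/(y^2,x^{2\delta})$. Successive approximation modulo $I\mathfrak m^r$ brings it to the form
$$F=y^2-x^\nu+\sum t_\mu\mu,\qquad\mu\in\{x^i,\ x^iy:0\le i<2\delta\},$$
without changing it modulo $I$.

Give $t_\mu$ the weight $\mathrm{wt}(\mu)-2\nu$, which is never zero. The parameters $t^+$ of positive weight belong to the monomials $x^iy$ with $\delta<i<2\delta$. They generate the ideal of $A_0$ in $R/I$. The parameters $t^-$ of negative weight lie in $I$.

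Up to an isomorphism of Tjurina algebras, the $dt_\mu$ are the components of the map sending $(\dot h,\dot f)$ to the class of $\dot hy-\dot f$. The Tjurina ideal of the original equation contains its $y$-derivative $\bar h$. So its Tjurina algebra is a quotient of $N_0$, and by (1) the $dt_\mu$ are independent. By (2), the $dt'$ are independent on $A_0$, because $a_0\ge2\delta\geq\delta+1$.

The subspace $A_0$ has codimension exactly $\delta-1$ in $A$, since $2\delta\le\deg\bar h$. Choose $z^-$ so that $(2,t^-,z^-)$ minimally generates $I$. Choose $z^0$ so that $(t',z^0)$ restricts to formal coordinates on $A_0$. Then
$$R=W[[t^-,z^-,t^+,t',z^0]].$$
Give $z^-$ weight $-1$, and give $t',z^0$ weight 0. Now $Z_s^+$ and $Z_s^0$ are the spectra $\widehat A$ and $\widehat A_0$ of the completed local rings of $A$ and $A_0$ at $o$.

**Step 4: the hypotheses on $D$, in both cases.** On $Z^+$ we have $F\in(x,y)^2$, so $Z^+\subset D$.

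In $\operatorname{Spec}R$, the set $D$ is the union of $V(c)$ and the sets $V(J_\xi)$ for $\xi\in\Sigma$. Here $J_\xi$ is the kernel of the map from $R$ to the relative Tjurina algebra above $\xi$, which is finite over $R$.

For $\xi\ne0$ the normal form has coefficients in $W[t']$, which $\theta$ kills. So $J_\xi$ is $\theta$-stable. So is $(c)$, since $c$ is a unit times an element of $W[t']$.

For $\xi=0$, the equation $F$ and its two partial derivatives are eigenvectors of
$$\theta-\mathrm{wt}(x)\,x\partial_x-\mathrm{wt}(y)\,y\partial_y.$$
So $J_0$ is $\theta$-stable too.

Each component of $D$ is given by a minimal prime of one of these ideals, and this prime does not contain 2. By Seidenberg's theorem, minimal primes of a differential ideal in a noetherian $\mathbb Q$-algebra are differential. Applying this in $R[1/2]$ shows that Proposition 3.1 applies. Taking the constant sheaf on $Z^0_s=Z^+_s$ proves (a).

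**Step 5: the sheaf $\mathcal E$.** For (b) it remains to show that $\mathcal E|_{\widehat A}\cong p^*(\mathcal E|_{\widehat A_0})$.

Let $z$ be a geometric point of $\widehat A$. Every singular point of its curve specializes to a point above $\Sigma$. The $x$-coordinate of a singular point is a root of $(f')^2+(h')^2f$. In $(R/I)[[x]]$ this is $x^{4\delta}$ times a unit. So the only singular point specializing to $x=0$ is the one at $x=0$, and its invariant is $\delta$.

The positions and invariants of the other singular points, and the vanishing of $c$, are determined by the normal forms of Step 1 at the points $\xi\ne0$. These leave $x$ unchanged, and modulo $I$ they are defined over $k[[t']]$. The points $z$ and $p(z)$ have the same image in $\operatorname{Spec}k[[t']]$.

Hence the locally closed subset $B\times_A\widehat A$ of $\widehat A\times\mathbb A^r$ is the inverse image under $p$ of $B\times_A\widehat A_0$. Base change for $\beta_!$ gives the claim. ∎

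## 5. Proof of Theorem 3(a)

We first show that
$$H^j_c(D_s\cap\{c\ne0\},\Psi)=0\qquad\text{for }j>d+2g+2.\tag{5.1}$$

For a free action of a finite group $\Gamma$ on a variety $T$, there is a spectral sequence $H_a(\Gamma,H_c^b(T))\Rightarrow H_c^{b-a}(T/\Gamma)$. By Lemma 4.1, it therefore suffices to prove the same bound on each $T_{\boldsymbol\delta}$. By Proposition 4.2(a), we may restrict to the closed subset $T'$ where the singularity above $\xi_1$ is cuspidal.

Let $\mathcal P\subset\mathcal G_s$ be the group of substitutions $x\mapsto x+b$, $y\mapsto ey+\alpha$ with $\deg\alpha\le\delta$. It has dimension $\delta+3$. We claim that the action map $\mathcal P\times B\to T'$ is finite and bijective.

The translation is determined by $\xi_1$, so suppose $\xi_1=0$. By §4.1 there is an $\alpha$ of degree at most $\delta$ with $x^\nu\mid f+h\alpha+\alpha^2$. It is unique, and integral over the coordinate ring of $T'$, because of the triangular equations
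$$\alpha_i^2=f_{2i}+\sum_{j>\delta}h_j\alpha_{2i-j}\qquad(0\le i\le\delta).$$
Finally, $e^2$ is the nowhere vanishing coefficient of $x^\nu$ in $f+h\alpha+\alpha^2$. This proves the claim.

By equivariance,
$$R\Gamma_c(T',\Psi)\cong R\Gamma_c(\mathcal P)\otimes R\Gamma_c(A,\mathcal M).\tag{5.2}$$

All curves in $A$ are reduced, so they have finitely many singular points. The same uniqueness argument then shows that $\mathcal P\times A\to Y_s$ is quasi-finite. By (P1) and equivariance, $\Psi|_A$ and $\mathcal M$ lie in $P^{\le d-\delta-3}$. By (P2), $\iota^!\mathcal M\in P^{\le d-4}$.

The substitution $x\mapsto t^2x$, $y\mapsto t^\nu y$ acts on the free coordinates $h_i,f_i$ of $A$ with the positive weights $2i-\nu$ and $2i-2\nu$. It preserves $A_0$ and $B$. Applying (H1) on $A$ and on $A_0$ gives
$$R\Gamma_c(A,\mathcal M)\cong R\Gamma_c(A_0,\iota^!\mathcal M),$$
since both sides are the costalk of $\mathcal M$ at the fixed point.

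By Proposition 4.2(b), $\iota^!\mathcal M$ is supported on $A\cap\{h=0\}$, which has dimension $2g-2\delta$. By (P3), $H^j_c(A,\mathcal M)=0$ for $j>d-4+2g-2\delta$. The factor $R\Gamma_c(\mathcal P)$ in (5.2) adds at most $2\delta+6$ to the degree. This proves (5.1).

Now put $Y^1=\{c=1\}$. Some one-parameter subgroup of $\mathcal G$ acts on $c$ with weight 1: take $(a,e)=(t,t^g)$ for $n$ odd and $(a,e)=(1,t^{-1})$ for $n$ even. It identifies $\{c\ne0\}$ with $\mathbb G_m\times Y^1$, compatibly with $\mathcal L$. By the Künneth formula and (5.1),
$$H_c^j(D_s\cap Y^1,\Psi)=0\qquad\text{for }j>d+2g.$$
Moreover $d+2g\le2d_n-g-1$, because $d_n\ge3g+2$.

The substitution $x\mapsto t^{-2}x$, $y\mapsto t^{-n}y$ acts on the affine space $Y^1$ with positive weights. By (2.1), the cone of specialization for $U_n$ therefore lies in degrees at most $2d_n-g-1$. This proves the theorem for $\mathbb F_\ell$-sheaves.

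For a free $\mathbb Z_\ell$-sheaf the cone is a perfect complex, and the same bound follows by reduction modulo $\ell$ and Nakayama's lemma. ∎

## 6. Betti numbers and traces

*Proof of Theorem 3(b).* By choosing a lattice, we reduce to $\mathbb F_\ell$-coefficients. Since $U_n$ is affine, we need only consider $H^i$ with $i\le d_n$.

**Slicing.** For a general affine $i$-plane $\Lambda_s\subset Y^1_s$, the restriction
$$H^i(U_{n,s},\mathcal L)\to H^i(U_{n,s}\cap\Lambda_s,\mathcal L)$$
is injective. This is Deligne's weak Lefschetz theorem, applied one hyperplane at a time. (For an open immersion $j$ into $\mathbb P^N$, the complex $j_*\mathcal L$ commutes with restriction to a general hyperplane. Its compactly supported cohomology off that hyperplane lies in degrees at least $N$, by Artin vanishing.) Lift $\Lambda_s$ to a plane $\Lambda$ over $W$, and put $U'=U_n\cap\Lambda$.

**Middle cohomology.** The scheme $V=\mathbb G_m\times U'$ is the complement of a homogeneous hypersurface in $\mathbb A_W^{i+1}$. Let $j$ be its inclusion.

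By theorems of Gabber, extension by zero along an affine open immersion is perverse t-exact over $W$, and so is the vanishing cycle functor shifted by $-1$ ([Il1, §4], [Il2, §2]). So the vanishing cycle complex of $j_!\mathcal L^\vee$, shifted by $i+1$, is perverse on $\mathbb A^{i+1}_s$. That complex is the restriction of $\Psi j_!\mathcal L^\vee$ to the hypersurface.

By Artin vanishing, its compactly supported cohomology lies in degrees at least $i+1$. Thus (2.1) gives an injection
$$H_c^{i+1}(V_s,\mathcal L^\vee)\hookrightarrow H_c^{i+1}(V_{\bar\eta},\mathcal L^\vee).$$
On either fibre, $H_c^{i+1}(V,\mathcal L^\vee)=H^i_c(U',\mathcal L^\vee)$, which is dual to $H^i(U',\mathcal L)$. Hence
$$\dim H^i(U'_s,\mathcal L)\le\dim H^i(U'_{\bar\eta},\mathcal L).$$

**Counting cells.** We use the Morse theory argument of Andreotti–Frankel and Milnor. Identify the field of $\bar\eta$ with $\mathbb C$. For $z\in\Lambda(\mathbb C)$, let $P_z$ be the monic polynomial of degree $n$ obtained by completing the square. Its coefficients have degree at most 2 in $z$. Then
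$$U'(\mathbb C)\cong\{(z,a,b):\ aP_z+bP_z'=1,\ \deg a<n-1,\ \deg b<n\}\subset\mathbb C^{i+2n-1}.$$
This closed submanifold is defined by $2n-1$ equations of degree at most 3. Their differentials are independent, because the Sylvester matrix is invertible.

The squared distance from a general point is a proper Morse function on it. Its critical points are nondegenerate solutions of the real Lagrange multiplier system. That system has $2i+4(2n-1)\le11n$ unknowns and equations of degree at most 3.

By Bézout's theorem, $U'(\mathbb C)$ has the homotopy type of a complex with at most $3^{11n}$ cells. This proves the bound on the special fibre. Taking $\Lambda=Y^1$ proves it on the generic fibre. ∎

Put $H_i(\mathcal L)=H_c^{2d_n-i}(U_{n,\bar\eta},\mathcal L)(d_n)$. As a vector space, this is the $i$-th homology of $\mathrm{Conf}_n(\mathbb C)$ with coefficients in $\mathcal L$.

**Corollary 6.1.** Let $q$ be a power of 2 and let $\mathcal L_0$ be an equivariant lisse free $\mathbb Z_\ell$-sheaf on $U_{W(\mathbb F_q)}$. Let $\mathcal L$ be a direct summand of $\mathcal L_0\otimes\mathbb Q_\ell$ that is pure of weight 0. For every integer $0\le I\le g$,
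$$q^{-d_n}\!\!\sum_{z\in U_n(\mathbb F_q)}\!\!\operatorname{tr}(\mathrm{Frob}_z\mid\mathcal L)=\sum_{i<I}(-1)^i\operatorname{tr}(\mathrm{Frob}_q\mid H_i(\mathcal L))+O\big(3^{11n}\operatorname{rk}(\mathcal L)\,q^{-I/2}\big).$$
The implied constant is absolute, and $\mathrm{Frob}_q$ is any lift of geometric Frobenius.

*Proof.* Apply the Grothendieck–Lefschetz trace formula. Specialization is Galois equivariant, so Theorem 3(a) identifies the terms with $i<I$. Bound the others using Deligne's weight bound and Theorem 3(b). ∎

We also need to pass from equations to fields. For the double cover $\pi:C\to\mathbb P^1$ attached to $K\in\mathcal F_n(q)$, one has $\pi_*\mathcal O_C\cong\mathcal O\oplus\mathcal O(-m)$ [Be, §3.1]. So $y$ is unique up to a scalar and the addition of a polynomial of degree at most $m$.

Choose a place above $\infty$ and require $y/x^m$ to vanish there. The condition $c=1$ then fixes the scalar, since squaring is bijective on $\mathbb F_q$. This leaves $q^{g+1}$ choices of $y$ for each place. Two choices give the same equation exactly when they are conjugate. So every $K$ arises from the same number of points of $U_n(\mathbb F_q)$.

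By [BJ, Lemma 2.3], $\#\mathcal F_n(q)=2^{1-u}(1-q^{-1})q^n$. Hence
$$\#U_n(\mathbb F_q)=(1-q^{-1})\,q^{d_n}.\tag{6.1}$$

## 7. Proof of Theorem 1

Put $G=H\rtimes\langle\sigma\rangle$. Its involutions generate it, and its Sylow 2-subgroups have order 2. Consequently the involutions in any subgroup are conjugate in that subgroup, commuting involutions are equal, and $M$ has odd order.

Let $\widetilde G\to G$ be a Schur cover, with kernel $M$. Each involution $a\in G$ has a unique lift $\tilde a$ of order 2. Let $\mathrm{Hur}_n\to\mathrm{Conf}_n(\mathbb C)$ be the covering given by the braid action on $n$-tuples of involutions that generate $G$. We use two known results.

* **Components** (Conway–Parker, Fried–Völklein, Ellenberg–Venkatesh–Westerland; see [Wo, §§2–3]). For large $n$, the product $\tilde a_1\cdots\tilde a_n$ gives a bijection from $\pi_0(\mathrm{Hur}_n)$ to the set of elements of $\widetilde G$ with image $n$ in $\mathbb Z/2$.
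* **Stable homology** [LL, §1.4]. There are $I_0,J_0$, depending only on $G$, such that for $n>I_0i+J_0$ every component $Z$ satisfies $H_i(Z,\mathbb Q)\xrightarrow{\sim}H_i(\mathrm{Conf}_n(\mathbb C),\mathbb Q)$.

**A model over $\mathbb Z_2$.** Let $C\to U$ be the universal curve and $\tau$ its hyperelliptic involution. Let $\infty_+$ be the section above $\infty$ where $y/x^m=0$. Let $X\to U_{\mathbb Z_2}$ parametrize the following data:

* an étale $H$-torsor $E\to C$ with geometrically connected fibres over the base;
* a point of $E$ above $\infty_+$;
* a $\sigma$-semilinear involution of $E$ lifting $\tau$, which fixes that point if $n$ is odd.

Since $|H|$ is odd and $C$ is smooth and proper over $U$, the pointed torsors form a finite étale $U$-scheme. This is the specialization theorem for the prime-to-2 fundamental group [SGA1, X and XIII]. The lifts of $\tau$ form an open and closed subscheme of a finite étale Isom scheme. So $X\to U_{\mathbb Z_2}$ is finite étale. It is $\mathcal G$-equivariant because $(C,\tau,\infty_+)$ is.

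Over $\mathbb C$, the curve $E$ is a $G$-cover of $\mathbb P^1$. This identifies $X|_{U_n}$ with $\mathbb A^{g+1}$ times the part of $\mathrm{Hur}_n$ where $a_1\cdots a_n=\sigma^n$. In particular $X\to U$ has degree at most $|H|^n$. For large $n$, its complex components are indexed by
$$\zeta=\tilde a_1\cdots\tilde a_n\tilde\sigma^n\in M.$$

**The components over $\mathbb Z_2$.** Restrict the class of $\widetilde G$ to $H^2(H,M)$ and pull it back by $E$ to $H^2(C,M)=M(-1)$, fibre by fibre. This defines a morphism $\omega:X\to M(-1)$ to a finite étale $\mathbb Z_2$-scheme.

Over $\mathbb C$, the orbifold $[C/\tau]$ has $H^2([C/\tau],M)=M$, since $|M|$ is odd. By the standard presentation of its fundamental group, the obstruction to lifting its $G$-torsor to $\widetilde G$ is $\zeta^{\pm1}$. The map $C\to[C/\tau]$ has degree 2, so $\omega=\zeta^{\pm2}$, with a fixed sign. Squaring is bijective on $M$. So, for large $n$, the fibres of $\omega$ in characteristic 0 are exactly the geometric components.

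**Counting points.** The scheme $M(-1)$ has $\#M[q-1]$ points over $\mathbb F_q$, and each lifts to $W(\mathbb F_q)$. For such a point let $\rho:X'\to U_{W(\mathbb F_q)}$ be the corresponding fibre of $\omega$. Write $\rho_*\mathbb Q_\ell=\mathbb Q_\ell\oplus\mathcal L$.

By the stable homology theorem, $H_i(\mathcal L)=0$ when $n>I_0i+J_0$. Apply Corollary 6.1 with $I=\lceil2\gamma g\rceil$, where $\gamma>0$ is small and $g$ is large in terms of $G$. Summing over the points of $M(-1)$ and using (6.1), we get
$$\frac{\#X|_{U_n}(\mathbb F_q)}{\#U_n(\mathbb F_q)}=\#M[q-1]+O\big(|M|\,(3^{11}|H|)^n\,q^{-\gamma g}\big).\tag{7.1}$$

Finally, fix a point of $U_n(\mathbb F_q)$ with function field $K$. Let $K^\sharp/K$ be the extension with group $\Pi_K$, and fix a place of $K^\sharp$ above $\infty_+$. Write $\mathrm{Gal}(K^\sharp/\mathbb F_q(x))=\Pi_K\rtimes\langle\tau\rangle$. For $n$ odd, take $\tau$ in the decomposition group of the chosen place.

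The rational points of $X$ above our point correspond to the surjections $\Pi_K\rtimes\langle\tau\rangle\to G$ compatible with the maps to $\mathbb Z/2$, with $\tau\mapsto\sigma$ if $n$ is odd. If $n$ is even, $\tau$ may map to any of the $[H:H^\sigma]$ involutions of $G$, and these are all conjugate under $H$. So the number of rational points in the fibre is
$$[H:H^\sigma]^u\cdot\#\mathrm{Sur}_{\mathbb Z/2}(\Pi_K,H).$$
Theorem 1 now follows from (7.1). ∎

## 8. Proof of Theorem 2

Andrade and Keating (for odd $q$) and MacMillan (for even $q$) predict the same formula for the mean value [Mac, Conjectures 2.1 and 3.1]. After rescaling the variables by $\log q$, it reads
$$Q_r(q;g)=\frac{(-1)^{r(r-1)/2}2^r}{r!\,(2\pi i)^r}\oint\!\cdots\!\oint\frac{\mathcal A(q;w)\,\prod_{i<j}(w_i^2-w_j^2)^2\;e^{g\sum w_j}}{\prod_{i\le j}(1-e^{-w_i-w_j})\,\prod_jw_j^{2r-1}}\,dw.$$
The arithmetic factor is
$$\mathcal A(q;w)=\prod_{l\ge1}a(q^{-l};e^{-lw_1},\dots,e^{-lw_r})^{\pi_l(q)},\qquad \pi_l(q)=\frac1l\sum_{j\mid l}\mu(l/j)q^j,$$
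where
$$a(Z;T)=\frac{\prod_{i\le j}(1-ZT_iT_j)}{1+Z}\Big(Z+\tfrac12\prod_j(1-Z^{1/2}T_j)^{-1}+\tfrac12\prod_j(1+Z^{1/2}T_j)^{-1}\Big).$$

**Analyticity in $z=1/q$.** The function $a$ is a power series in $Z$ with constant term 1 and no linear term. So for $|w_j|\le1$ and small complex $z$, the $l$-th value of $a$ is $1+O_r((81|z|^2)^l)$. Also $|\pi_l(1/z)|\le|z|^{-l}$.

Hence the series for $\log\mathcal A$ converges uniformly on a disc $|z|\le\rho$, where $\rho<1$ depends only on $r$. Integrating over $|w_j|=1$, we see that $Q_r(1/z;g)$ is holomorphic on this disc and is $O_r(e^{rg})$ there.

**The sheaf.** Let $n=2g+1$ and $\kappa=(g-17)/17$. Let $\mathcal V$ be the first $\ell$-adic cohomology sheaf of the universal curve over $U_{\mathbb Z[1/\ell]}$. Put
$$\mathcal L=\bigoplus_{k_1+\dots+k_r\text{ even}}\big(\wedge^{k_1}\mathcal V\otimes\dots\otimes\wedge^{k_r}\mathcal V\big)\big(\tfrac12\textstyle\sum k_i\big).$$
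It is pure of weight 0, has rank at most $4^{gr}$, and has an equivariant lattice.

Expand $L(\frac12,\chi_K)^r=\det(1-q^{-1/2}\mathrm{Frob}\mid\mathcal V)^r$. The terms of odd degree average to zero, because the constant quadratic twist negates Frobenius. So the mean value $\mathsf M(q)$ of $L(\frac12,\chi_K)^r$ is the average trace of $\mathcal L$ over $U_n(\mathbb F_q)$.

We use two results for odd primes $p\neq\ell$. Both come from [BDPW, §1.1], combined with the uniform stability bound $(n-35)/34=\kappa$ of [MPPR, §1.2].

1. For $i\le\kappa$, all eigenvalues of $\mathrm{Frob}_p$ on the $i$-th homology of $\mathrm{Conf}_n$, with coefficients in an irreducible symplectic local system normalized to weight 0, equal $p^{-i}$.
2. One has $\mathsf M(p)=Q_r(p;g)+O(4^{g(r+1)}p^{-\kappa/2})$, with a constant independent of $p$.

**Transfer to characteristic 2.** The spaces $H_i(\mathcal L)$ are representations of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$. For fixed $g$ they agree with the homology in characteristic $p$ for all large $p$, by constructibility. By (1) and Chebotarev's theorem, for $i\le\kappa$ the semisimplification of $H_i(\mathcal L)$ is a sum of copies of $\mathbb Q_\ell(i)$. Put
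$$P_g(z)=\sum_{i\le\kappa}(-1)^i\dim H_i(\mathcal L)\,z^i.$$
Corollary 6.1, with $I=\lfloor\kappa\rfloor+1$, gives for every power $q$ of 2
$$(1-q^{-1})\,\mathsf M(q)=P_g(1/q)+O\big(3^{11n}4^{gr}q^{-\kappa/2}\big).\tag{8.1}$$

It remains to estimate
$$E_g(z)=P_g(z)-(1-z)\,Q_r(1/z;g).$$
This function is holomorphic on $|z|\le\rho$. By Theorem 3(b) it is bounded there by $B^g$, for some $B$ depending only on $r$.

Fix $g$ and let $p\to\infty$ through odd primes. The trace formula and Deligne's bound give $(1-p^{-1})\mathsf M(p)=P_g(1/p)+O_{g,r}(p^{-\kappa/2})$. With (2), this shows that $E_g(1/p)=O_{g,r}(p^{-\kappa/2})$. So $E_g$ vanishes at 0 to order at least $\kappa/2$.

By the Schwarz lemma,
$$|E_g(1/q)|\le B^g(\rho q)^{-\kappa/2}\qquad\text{for all }q\ge1/\rho.$$
Together with (8.1), this proves Theorem 2. ∎
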